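# An O(log² depth)-Competitive Algorithm for Online Multi-level Aggregation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic, polynomial-time, $O(\log^2 D)$-competitive algorithm for online multi-level aggregation with deadlines on trees of depth $D$. The best previous bound in terms of depth was $D$. The depth can be replaced by the caterpillar dimension, so the ratio is also $O((\log\log n)^2)$ on every $n$-node tree, improving on $O(\log n)$. The same competitive ratios hold for general delay costs.

## 1. Introduction

### The problem

A tree $T$ with node set $V$, root $r$ and weights $c(v)>0$ is known in advance. The edge-weighted problem reduces to this one without loss [5, §2]. Every node counts as its own ancestor. A *service* is a subtree containing $r$, sent at some time. It *visits* its nodes and costs their total weight.

Finitely many requests arrive online. Request $q$ has a location $v_q$ and an arrival time $a_q$. All its data are revealed at time $a_q$, before any service at that time. It is served by the first service at a time $\ge a_q$ that visits $v_q$. We consider three versions.

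* **Deadlines.** Request $q$ must be served within its *window* $[a_q,d_q]$.
* **Penalties.** If $q$ is not served within its window, a penalty $\pi_q\in(0,\infty]$ is paid. Deadlines are the case $\pi_q=\infty$.
* **Delays.** Every request must be served, and serving $q$ at time $t$ costs an additional $f_q(t)\in[0,\infty]$. Here $f_q$ is nondecreasing and left-continuous, $f_q(a_q)=0$, and $f_q(t)\to\infty$.

Let $D$ be the largest number of nodes on a root–leaf path. The *caterpillar dimension* $H$ is the least number such that $V$ can be partitioned into downward paths with every root–leaf path meeting at most $H$ of them. Clearly $H\le D$, and the heavy-path decomposition gives $H\le 1+\log_2|V|$.

### Previous results

For deadlines, Bienkowski et al. [4] obtained the ratio $D^22^D$, and Buchbinder, Feldman, Naor and Talmon [5] improved it to $O(D)$. For delays, Azar and Touitou [2] obtained $O(D^2)$. The best bounds known before this paper are as follows.

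| Version | Ratio | Source |
|---|---|---|
| Deadlines | $D$ | McMahan [12]; Ahmadian, Chawla, Kumar, Purohit and Zhang [1] |
| Delays | $2D$ | Ahmadian et al. [1] |
| Deadlines | $e(4H+2)$ | Lin and Turoczy [11] |
| Both | $O(\log \lvert V\rvert)$ | Azar and Touitou [3] |

To our knowledge, no ratio $o(D)$ was known for general trees, even with randomization and unlimited computation. The best lower bound is 4 [4].

### New result

**Theorem 1.** *Each of the three versions has a deterministic $O(\log^2(H+1))$-competitive online algorithm. In particular, the ratio is $O(\log^2 D)$ and $O((\log\log|V|)^2)$. For deadlines, the algorithm runs in polynomial time.*

We make no running-time claim for penalties or delays, and we have not optimized constants. Whether a constant ratio is possible remains open.

The core of the paper is the following proposition. Throughout, $L=\lfloor\log_2D\rfloor+1$.

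**Proposition 2.** *The penalty version has a deterministic online algorithm of cost at most $11000\,L^2\cdot\mathrm{OPT}$.*

Sections 2–5 prove the proposition, and Sections 6–7 deduce Theorem 1. A reader interested only in deadlines can take every request below to be accepted, and every live request to be credible and trusted.

### Approach

Suppose we knew the probability $p(v,x)$ that a near-optimal schedule will not visit $v$ between now and time $x$. That schedule has already served any known request below $v$ with deadline $x$ with at least this probability. So each node can run a threshold rule that releases requests for service once this probability is large.

The difficulty is that each of the up to $D$ ancestors of a node $u$ may cause separate visits to $u$. We choose a node's thresholds according to the largest power of two dividing its depth, as in a Fenwick tree [6]. Then only $L$ ancestors matter for $u$, and each causes $O(L)$ visits per optimal visit.

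The input is adversarial, so there are no true probabilities. We construct substitutes by *defensive forecasting* [13, 7]. Each probabilistic step of the analysis is written as a continuous bet, and a fixed point gives forecasts under which the sum of these steps holds for every possible future.

Following the posterior of the offline optimum is also the theme of [9], which treats other problems through minimax. The rounding in Lemma 4 and the doubling along paths in Section 6 use ideas from [4]. The reduction from delays to penalties follows the idea of [8].

## 2. A reference schedule

Let $Q_v$ be the set of requests located in the subtree rooted at $v$.

We first label each request *accepted* or *rejected* by a standard primal–dual rule. This is only bookkeeping, and it sends no services. Each node $v$ has a counter in $[0,c(v)]$, initially 0, and a growing list of times called *boundaries*.

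Request $q$ is processed at time $d_q$, with ties in a fixed order. An ancestor $v$ of $v_q$ is *open* if all its boundaries so far are earlier than $a_q$.

* If $\pi_q$ suffices to fill the counters of all open nodes, then $q$ is accepted and pays exactly enough to fill them. Each open node gets a boundary at $d_q$, and its counter is reset to 0.
* Otherwise $q$ is rejected. It pays $\pi_q$ into the counters of the open nodes, without overflowing any.

Let $g_1<\dots<g_{n_v}$ be the boundaries of $v$. The *phases* of $v$ are the intervals
$$(-\infty,g_1],\ (g_1,g_2],\ \dots,\ (g_{n_v},\infty).$$
By construction, every phase but the last contains the window of an accepted request of $Q_v$. Also, the window of every accepted request of $Q_v$ contains a boundary of $v$.

**Lemma 3.** $\sum_v c(v)n_v\le \mathrm{OPT}$ *and* $\sum_{q\text{ rejected}}\pi_q\le\mathrm{OPT}$.

*Proof.* Both sums are at most the total payment into counters, so we bound that payment. A request that the optimum does not serve within its window pays at most its penalty.

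The requests that pay into the counter of $v$ after its $(j-1)$st reset and before its $j$th pay at most $c(v)$ to it in total. Their windows lie in the $j$th phase of $v$. If the optimum serves any of them within its window, it visits $v$ during that phase. Hence the remaining payments total at most the service cost of the optimum. ∎

The following sets depend on the whole input and are used only in the analysis.

**Lemma 4.** *There are finite sets of times $N_v$, for $v\in V$, such that:*

* **(N1)** *$N_u\subseteq N_w$ whenever $w$ is an ancestor of $u$.*
* **(N2)** *The window of every accepted request of $Q_v$ meets $N_v$.*
* **(N3)** *$|N_v|\le 2n_v$.*
* **(N4)** *Every phase of $v$ contains at most two points of $N_v$, and every phase but the last contains at least one.*

*Proof.* Let $N_r$ be the set of boundaries of $r$. Now let $v$ have parent $w$. For a boundary $g$ of $v$, let $g^-$ be the last point of $N_w$ at or before $g$, and let $g^+$ be the first point of $N_w$ at or after $g$, when these exist. Let $N_v$ consist of all these points. This gives (N1) and (N3).

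The window of an accepted request of $Q_v$ contains a boundary $g$ of $v$ and, by induction, a point of $N_w$. It therefore contains $g^-$ or $g^+$. This gives (N2), and hence the lower bound in (N4).

Finally, the only points of $N_v$ that can lie in the $j$th phase are $g_{j-1}^+$ and $g_j^-$. ∎

## 3. Forecasts and bets

A *round* is a time $t$ that is the deadline of some request. At the start of the round we process the requests with deadline $t$ as in Section 2. A request $q$ is *live* if $a_q\le t\le d_q$. Let $X_t$ consist of the deadlines of the live requests together with $\infty$. Its least element is $t$.

A *forecast* in round $t$ is a vector $p$ with entries in $[0,1]$. It has a coordinate $p(v,x)$ for each $v\in V$ and $x\in X_t$, and a coordinate $p(q)$ for each live request $q$. It must satisfy these conditions:

* $p(v,t)=1$, $p(v,\infty)=0$, and $p(v,x)$ is nonincreasing in $x$.
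* $p(w,x)\le p(u,x)$ whenever $w$ is an ancestor of $u$.
* $p(q)=0$ if $\pi_q=\infty$, and $p(q)=\mathbf 1[q\text{ is rejected}]$ if $d_q=t$.

The forecasts form a polytope $K_t$ that is known at time $t$. By (N1), it contains the *truth* $z_t$, defined by $z_t(v,\infty)=0$ and
$$z_t(v,x)=\mathbf 1\big[N_v\cap(t,x]=\emptyset\big]\quad(x<\infty),\qquad z_t(q)=\mathbf 1[q\text{ is rejected}].$$

A *run* is an input together with an **arbitrary** choice of a forecast $p_t\in K_t$ in each round.

A *bet* in round $t$ is a continuous map $b$ from $K_t$ to the ambient Euclidean space. Its *value* is $\langle b(p_t),p_t\rangle$, and its *payoff* is $\langle b(p_t),z_t\rangle$. A *strategy* chooses the bet of round $t$ using only the requests revealed by time $t$ and the forecasts of earlier rounds.

For real quantities $A$ and $B$ determined by the run, write $A\preccurlyeq B$ if there is a strategy such that, in every run,
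$$A\le B+\text{total value}-\text{total payoff}.$$
Strategies can be added and scaled. Hence $\preccurlyeq$ is transitive and is preserved by nonnegative linear combinations. It is also implied by $\le$.

**Lemma 5.** *If $A\preccurlyeq B$, then forecasts can be chosen online and deterministically so that $A\le B$ on every input.*

*Proof.* Let $b$ be the strategy's bet in round $t$, and let $P$ be the Euclidean projection onto $K_t$. By Brouwer's theorem, the map $p\mapsto P(p-b(p))$ has a fixed point in $K_t$. Let $p_t$ be the lexicographically least one.

The optimality condition for the projection gives $\langle b(p_t),p_t-y\rangle\le0$ for every $y\in K_t$. In particular this holds for $y=z_t$. So the value is at most the payoff in every round. ∎

### A staking rule

For $a\ne a'$, define
$$\operatorname{ramp}(y;a,a')=\min\Big\{1,\max\Big\{0,\frac{y-a}{a'-a}\Big\}\Big\}.$$
This function is 0 at $a$ and 1 at $a'$.

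All our bets use the following rule. Before the forecast is chosen, we have a remaining budget $\kappa\in[0,1]$ and a list $q_1,\dots,q_k$ of *candidate* requests, sorted by deadline. Each candidate has a continuous *intensity* $\lambda_i(p)\in[0,1]$. The *stake* on $q_i$ is
$$\sigma_{q_i}(p)=\min\Big\{\kappa,\max_{j\le i}\lambda_j(p)\Big\}-\min\Big\{\kappa,\max_{j<i}\lambda_j(p)\Big\},$$
where an empty maximum is 0.

The stakes are continuous and nonnegative, and a stake is positive only if its intensity is positive. Their sum is at most $\kappa$, with equality if some intensity is 1. After the round, the stakes at $p_t$ are deducted from the budget.

## 4. Release processes

Put $\delta=1/(3L)$ and $\varepsilon=\delta/8$. A request $q$ is *credible* in round $t$ if it is live and $p_t(q)\le\varepsilon$.

Let $v$ be a node, and let $0\le\alpha<\beta\le1$ with $\gamma:=\beta-\alpha\ge\delta$. The process $\Pi(v,\alpha,\beta)$ keeps its own records of marked and released requests. In each round $t$ it does the following.

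1. It *marks* every live $q\in Q_v$ with $p_t(v,d_q)>\alpha$.
2. If some credible $q\in Q_v$ that it has not yet released has $p_t(v,d_q)\ge\beta$, it *flushes*: it *releases* all marked requests that it has not yet released.

The process ignores all other processes and all actual services. It has the following property.

> **(R)** If $q\in Q_v$ is credible in round $t$ and $p_t(v,d_q)\ge\beta$, then $q$ is released by the end of round $t$.

In particular, every accepted request of $Q_v$ is released by its deadline.

Divide the rounds into *cycles*, ending a cycle at each round with a flush. Such cycles are *complete*. Any rounds after the last flush form one incomplete cycle.

**Lemma 6.** *For each process $\Pi(v,\alpha,\beta)$ there is a strategy with the following properties in every run.*

1. *The value is nonnegative in every round, and it totals at least 1 over every complete cycle.*
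2. *The payoff totals at most $4/\gamma$ over any set of rounds within one cycle.*
3. *If round $t$ has positive payoff, then $N_v$ meets $(-\infty,t]$. If rounds $t<t'$ in different cycles both have positive payoff, then $N_v$ meets $(t,t']$.*

*Proof.* Give each cycle a budget of 1. The candidates in round $t$ are the live requests of $Q_v$ not released before that round. Candidate $q$ has intensity
$$\operatorname{ramp}\big(p(v,d_q);\,\alpha+\tfrac34\gamma,\,\beta\big)\cdot\operatorname{ramp}\big(p(q);\,2\varepsilon,\,\varepsilon\big).$$
For $\theta\in[\alpha,\alpha+\gamma/4]$, let $h_\theta=\min\{x\in X_t: p(v,x)\le\theta\}$. Write $\mathbb E_\theta$ for the uniform average over this range of $\theta$. Define the bet by
$$\langle b(p),y\rangle=\frac4\gamma\sum_q\sigma_q(p)\Big(y(v,d_q)-\mathbb E_\theta\, y(v,h_\theta)-y(q)\Big).\tag{1}$$
It is continuous in $p$, because $\Pr[h_\theta\le x]=\Pr[\theta\ge p(v,x)]$ is continuous.

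*Property 1.* If $\sigma_q(p)>0$, then $p(v,d_q)>\alpha+3\gamma/4$ and $p(q)<2\varepsilon\le\gamma/4$. Also $p(v,h_\theta)\le\alpha+\gamma/4$. So the bracket in (1) is at least $\gamma/4$ at $y=p$, and the value is at least the total stake. In a round with a flush, some intensity is 1. Hence every complete cycle spends its whole budget.

*Property 2.* The bracket is at most 1 at $y=z_t$, and the stakes in a cycle total at most 1.

*Property 3.* Suppose round $t$ has positive payoff. Since $z_t$ is a 0–1 vector, both of the following hold:

* (a) some accepted candidate $q$ has $N_v\cap(t,d_q]=\emptyset$;
* (b) some $\theta$ has $z_t(v,h_\theta)=0$.

By (a) and (N2), $N_v$ meets $(-\infty,t]$.

Now let $t'$ be a round with positive payoff in a later cycle, and let $q'$ be the candidate given by (a) in round $t'$. Suppose that $N_v\cap(t,t']=\emptyset$. Then $N_v\cap(t,d_{q'}]=\emptyset$, so (N2) forces $a_{q'}\le t$. Thus $q'$ is live in round $t$, and $z_t(v,d_{q'})=1$.

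Take $\theta$ and $h_\theta$ from (b) in round $t$. Monotonicity of $z_t$ gives $d_{q'}<h_\theta$, so $p_t(v,d_{q'})>\theta\ge\alpha$. Hence $q'$ is marked in round $t$ and is released by the end of that cycle. This contradicts its being a candidate in round $t'$. ∎

**Lemma 7.** *Consider a process $\Pi(v,\alpha,\beta)$.*

*(a) Its number of flushes is $\preccurlyeq(8/\gamma)\,n_v$.*

*(b) Suppose some rounds are flagged, by a rule that decides on each round using only information available at the end of that round. Then*
$$\#\{\text{cycles with a flagged round}\}\preccurlyeq\Big(2+\frac{12}\gamma\Big)\,\#\{\text{phases of }v\text{ with a flagged round}\}.$$

*Proof.* (a) Use the strategy of Lemma 6. Its total value is at least the number of flushes. By property 3, at most $|N_v|\le2n_v$ cycles contain a round with positive payoff. So the total payoff is at most $8n_v/\gamma$.

(b) Compute the bets and budgets of Lemma 6 in all rounds, but place the bet only if an earlier round in the same phase of $v$ was flagged. This condition is known before the forecast, so this is a strategy. It places no bets in phases without flagged rounds.

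Consider a phase whose flagged rounds lie in $k\ge1$ different cycles. Apart from the first and the last, these cycles are complete, lie inside the phase, and come after its first flagged round. So the value in this phase is at least $k-2$.

By (N4) and property 3, the rounds of this phase with positive payoff lie in at most three cycles. So the payoff in this phase is at most $12/\gamma$. Hence, within the phase,
$$k\le 2+12/\gamma+\text{value}-\text{payoff}.$$
Summing over phases proves (b). ∎

We next relate activity at an ancestor of $u$ to the quantity $n_u$. Define the auxiliary process $\Lambda_u=\Pi(u,\frac23,1)$.

For an ancestor $w$ of $u$, call round $t$ *$(w,u)$-flagged* if some $q\in Q_u$ satisfies all of the following:

* $q$ is credible in round $t$;
* $\Lambda_u$ has not released $q$ before round $t$;
* $p_t(w,d_q)\ge\frac13$.

**Lemma 8.** *The number $\Phi_{w,u}$ of phases of $w$ with a $(w,u)$-flagged round satisfies $\Phi_{w,u}\preccurlyeq288\,n_u$.*

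*Proof.* Let $F_u$ be the number of flushes of $\Lambda_u$. Lemma 7(a) gives $F_u\preccurlyeq24n_u$, so it suffices to show $\Phi_{w,u}\preccurlyeq12F_u$.

Give each phase of $w$ a budget of 1. The candidates in round $t$ are the live requests of $Q_u$ that $\Lambda_u$ has not released before that round. Candidate $q$ has intensity
$$\operatorname{ramp}\big(p(w,d_q);\tfrac14,\tfrac13\big)\cdot\operatorname{ramp}\big(p(q);2\varepsilon,\varepsilon\big).$$
The bet is
$$\langle b(p),y\rangle=6\sum_q\sigma_q(p)\big(y(w,d_q)-y(q)\big).\tag{2}$$

If $\sigma_q(p)>0$, then $p(w,d_q)-p(q)\ge\frac14-2\varepsilon\ge\frac16$. So the value is at least the total stake. A phase with a flagged round spends its whole budget, and therefore the total value is at least $\Phi_{w,u}$.

The payoff in each phase is at most 6. Suppose round $t$ has positive payoff. Then some accepted candidate $q$ has $N_w\cap(t,d_q]=\emptyset$. By (R), $\Lambda_u$ releases $q$ in a flush at some time $t'\in[t,d_q]$.

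The interval $(t,t']$ misses $N_w$, so by (N4) it contains no whole phase of $w$. Thus $t$ lies in the same phase of $w$ as $t'$, or in the preceding phase. It follows that at most $2F_u$ phases contain a round with positive payoff. The total payoff is at most $12F_u$. ∎

## 5. The algorithm

Give the root depth 1. The *rank* $i(v)\in\{0,\dots,L-1\}$ is the largest $i$ such that $2^i$ divides the depth of $v$. Set
$$\beta_v=\tfrac23-i(v)\,\delta,\qquad\alpha_v=\beta_v-\delta,\qquad\Pi_v=\Pi(v,\alpha_v,\beta_v).$$
Then $\frac13\le\alpha_v<\beta_v\le\frac23$, and
$$i(v)>i(w)\ \Longrightarrow\ \beta_v\le\alpha_w.\tag{3}$$

A request $q$ is *trusted* in round $t$ if it is live and has been credible in every round of $[a_q,t]$.

For $q\in Q_u$, let $\rho_u(q)$ be the first round in which $q$ is released by $\Pi_w$ for some ancestor $w$ of $u$. Put $\rho_u(q)=\infty$ if there is no such round. We say that $q$ is *due at $u$* in round $t$ if it is trusted, has not yet been served, and has $\rho_u(q)\le t$.

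> **Algorithm.** In round $t$, choose a forecast $p_t$ and update all release processes. If some request is due at $r$, send the largest rooted subtree in which every node has a due request.

We first analyze this rule for arbitrary forecasts. The choice of forecasts is made at the end of the section.

A request $q$ that is due at $u$ is also due at every node on the path from $u$ to $v_q$. Consequently:

> **(S)** When $u$ is visited, every request due at $u$ is served.

Call an ancestor $w$ of $u$ *relevant for $u$* if no node on the path from $w$ to $u$ has higher rank than $w$. Between two ancestors of $u$ of equal rank there is a node of higher rank. So the relevant ancestors of $u$ have distinct ranks, and there are at most $L$ of them.

Let $C_{w,u}$ be the number of cycles of $\Pi_w$ that contain a $(w,u)$-flagged round.

**Lemma 9.** *In every run, the number of visits to $u$ is at most $\sum_{w\text{ relevant for }u}C_{w,u}$.*

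*Proof.* Consider a visit to $u$ in round $t'$. Choose a request $q$ that is due at $u$ in that round, and put $t=\rho_u(q)\in[a_q,t']$.

Request $q$ is due at $u$ in every round of $[t,t']$. By (S), $u$ is not visited during $[t,t')$. Hence distinct visits give distinct rounds $t$. It remains to show that $t$ ends a cycle counted by $C_{w,u}$ for some relevant $w$.

Let $w$ be the deepest ancestor of $u$ such that $\Pi_w$ releases $q$ in round $t$. Let $s$ be the first round in which $\Pi_w$ marks $q$. Then $s$ lies in the cycle of $\Pi_w$ that ends at $t$, and
$$p_s(w,d_q)>\alpha_w\ge\tfrac13.$$
Note that $q$ is credible in every round of $[a_q,t]$.

*The node $w$ is relevant.* Otherwise some node $v$ on the path from $w$ to $u$ has higher rank than $w$. By (3),
$$p_s(v,d_q)\ge p_s(w,d_q)>\alpha_w\ge\beta_v.$$
By (R), $\Pi_v$ releases $q$ no later than round $s\le t$. This contradicts either $\rho_u(q)=t$ or the choice of $w$.

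*The round $s$ is $(w,u)$-flagged.* Otherwise $\Lambda_u$ released $q$ before round $s$, and so marked it in some round $s'<s$. Then $p_{s'}(u,d_q)>\frac23\ge\beta_u$. By (R), $\Pi_u$ releases $q$ no later than round $s'<t$. This contradicts $\rho_u(q)=t$. ∎

**Lemma 10.** *The algorithm's total penalty is finite and is $\preccurlyeq48L\sum_{q\text{ rejected}}\pi_q$.*

*Proof.* Suppose $q$ is trusted in round $d_q$. By (R), $\Pi_r$ has released it by the end of that round, so by (S) it is served in time. Thus a penalty is paid for $q$ only if $p_t(q)>\varepsilon$ in some round where $q$ is live. This never happens if $\pi_q=\infty$.

Give each request $q$ with finite penalty its own budget of 1 for its whole window. Apply the staking rule with $q$ as the only candidate and with intensity $\operatorname{ramp}(p(q);\varepsilon/2,\varepsilon)$. Place the bet
$$\langle b(p),y\rangle=\frac{2\pi_q}{\varepsilon}\,\sigma_q(p)\,y(q).$$

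The total value of these bets is nonnegative, and it is at least $\pi_q$ if $p_t(q)>\varepsilon$ in some round. Their total payoff is 0 if $q$ is accepted, and at most $2\pi_q/\varepsilon=48L\pi_q$ otherwise. Sum over $q$. ∎

**Proof of Proposition 2.** Lemma 7(b) with $\gamma=\delta$, followed by Lemma 8, gives
$$C_{w,u}\preccurlyeq(2+36L)\,\Phi_{w,u}\preccurlyeq 38L\cdot288\,n_u.$$
Each node has at most $L$ relevant ancestors. By Lemmas 9, 10 and 3,
$$\mathrm{ALG}\preccurlyeq10944L^2\sum_uc(u)n_u+48L\sum_{q\text{ rejected}}\pi_q\le11000L^2\cdot\mathrm{OPT}.\tag{4}$$
Choose the forecasts by Lemma 5, applied to the strategy just constructed for (4). ∎

## 6. Caterpillar dimension and delays

Write $\operatorname{span}(U)$ for the smallest rooted subtree containing a set $U$ of nodes.

**Lemma 11.** *One can compute in polynomial time a tree $T'$ of depth at most $H+1$, with weights $c'$, and a map $\varphi$ from $V$ to its nodes, such that every nonempty $U\subseteq V$ satisfies*
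$$c(\operatorname{span}U)\le c'(\operatorname{span}\varphi(U))\le5\,c(\operatorname{span}U).$$

*Proof.* Take a partition into paths that attains $H$. It can be found bottom-up, by joining each internal node to a child whose subtree has the largest caterpillar dimension.

For $v$ on a path $P$ of the partition, let $\ell(v)$ be the weight of $P$ from its top node through $v$. Put $\varphi(v)=(P,\lceil\log_2\ell(v)\rceil)$.

The nodes of $T'$ are these pairs, together with a new root $r'$ of weight $c(r)$. Node $(P,k)$ has weight $2^k$. Its parent is $r'$ if $r\in P$. Otherwise its parent is the image of the parent of the top node of $P$.

The ancestors of $\varphi(u)$ are therefore $r'$ and, for each path $P$ met on the way from $r$ to $u$, the image of the last node of $P$ on that way. So $T'$ has depth at most $H+1$.

Let $S=\operatorname{span}U$ and $S'=\operatorname{span}\varphi(U)$. For each path $P$ meeting $S$, let $v_P$ be the deepest node of $P\cap S$. Then $c(S)=\sum_P\ell(v_P)$.

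The description of ancestors shows that $\varphi(v_P)\in S'$ and that $S'\subseteq\varphi(S)\cup\{r'\}$. By a geometric sum, the nodes $(P,\cdot)$ of $S'$ have total weight between $\ell(v_P)$ and $4\ell(v_P)$. The root $r'$ adds $c(r)\le c(S)$. ∎

**Deadlines and penalties.** Move each request to $\varphi(v_q)$ and apply Proposition 2 on $T'$. Whenever that algorithm serves some requests, send the span of their original locations in $T$.

By Lemma 11, this costs no more than the simulated algorithm, and the optimum on $T'$ is at most $5\,\mathrm{OPT}$. The resulting ratio is $O(\log^2(H+1))$.

**Delays.** Let $q$ be the $j$th request to arrive, let $W_q$ be the weight of the path from $r$ to $v_q$, and put $\eta_q=2^{-j}W_q$. Replace $q$ by copies $k=0,\dots,j$, all located at $v_q$. Copy $k$ has window $[a_q,d_k]$, where
$$d_k=\max\{t:f_q(t)\le2^k\eta_q\}.$$
Its penalty is $2^k\eta_q$ if $k<j$, and $\infty$ if $k=j$. Run the penalty algorithm on these copies.

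Suppose a schedule serves $q$ at a time $s\le d_j$, and let $k$ be least with $s\le d_k$. The copies of $q$ then incur total penalty $Y=(2^k-1)\eta_q$. We have $f_q(s)\le2^k\eta_q$, and $f_q(s)>2^{k-1}\eta_q$ if $k\ge1$. Hence
$$Y\le2f_q(s)\qquad\text{and}\qquad f_q(s)\le Y+\eta_q.$$

A delay schedule that serves $q$ after $d_j$ pays more than $W_q$ in delay for it. Such a schedule can be improved by serving $q$ on arrival. So the penalty optimum is at most twice the delay optimum.

Conversely, our schedule serves $q$ by time $d_j$. Its cost in the delay instance exceeds its cost in the penalty instance by at most
$$\sum_q\eta_q\le\max_qW_q\le\mathrm{OPT}.$$
This proves the ratio in Theorem 1 for delays.

## 7. Polynomial time for deadlines

Assume rational input. We show that the algorithm of Proposition 2 can be implemented for deadlines in polynomial time, at the loss of a constant factor. Applying this on the tree $T'$ of Lemma 11 completes the proof of Theorem 1.

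### Making the root heaviest

Let $W(v)$ be the weight of the path from $r$ to $v$. Say that $v$ has *class* $k$ if $2^{k-1}<W(v)\le2^k$. Handle the requests at class-$k$ nodes separately, on the tree $\{v:W(v)\le2^k\}$ with the root's weight raised to $2^k$. In this tree the root is a heaviest node.

We claim that the optima of these instances sum to at most $8\,\mathrm{OPT}$. Consider a service $S$. Let $S_k$ be the span of its class-$k$ nodes (empty if there are none), and put
$$S_k^+=\{v\in S_k:W(v)>2^{k-2}\}.$$

Each component of $S_k^+$ contains a class-$k$ node, so it weighs more than $2^{k-2}$. The path above the component weighs at most $2^{k-2}$, and these paths cover $S_k\setminus S_k^+$. Thus $c(S_k)\le2c(S_k^+)$.

Each node lies in at most two of the sets $S_k^+$, so $\sum_kc(S_k)\le4c(S)$. The raised roots add at most $\sum_{k:S_k\ne\emptyset}2^k\le4c(S)$. This proves the claim. We may therefore assume $c(r)=\max_vc(v)$.

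### Monotonicity of the bet

With deadlines, all coordinates $p(q)$ are 0, and we drop them. Intensities are then nonincreasing along each candidate list, so only the first candidate receives a stake. If its deadline is $m$, this stake is $\sigma(p(v,m))$ for the appropriate node $v$ and a nondecreasing Lipschitz function $\sigma$.

By (1) and (2), the bet $b$ used for (4) is a nonnegative combination of polynomially many maps of the two forms
$$\sigma(p(v,m))\,e_{v,m}\qquad\text{and}\qquad\sigma(p(v,m))\Big(e_{v,m}-\sum_{x\in X_t\setminus\{t\}}\mu_x(p)\,e_{v,x}\Big).$$
Here the $e_{v,x}$ are unit vectors, and
$$\mu_x(p)=\Pr_\theta\big[p(v,x)\le\theta<p(v,x^-)\big],$$
where $x^-$ is the predecessor of $x$ in $X_t$.

These formulas define $b$ on the whole unit cube. They show that each coordinate of $b(p)$ is nonincreasing in every *other* coordinate of $p$.

Choose $\Gamma=c(r)\operatorname{poly}(|V|)$ large enough to bound the absolute value of every coordinate of $b$, and also its Lipschitz constant in its own variable. Then $p\mapsto p-b(p)/\Gamma$ preserves the coordinatewise order.

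The projection $P$ onto $K_t$ also preserves this order. To see this, let $y\le y'$ have projections $a$ and $a'$. The polytope $K_t$ contains their coordinatewise minimum $a\wedge a'$ and maximum $a\vee a'$. A coordinatewise check gives
$$\|a\wedge a'-y\|^2+\|a\vee a'-y'\|^2\le\|a-y\|^2+\|a'-y'\|^2.$$
Uniqueness of projections forces $a\wedge a'=a$.

### Computing a forecast

Consider the $j$th round, and let $k=|V||X_t|$ be the number of coordinates. Let $M$ be the least power of two that is at least $4j^2k\Gamma/c(r)$.

Let $G(p)$ be the vector $P(p-b(p)/\Gamma)$ with each coordinate rounded down to a multiple of $1/M$. Then $G$ maps $K_t$ to itself and preserves order.

Iterating $G$ from the least element of $K_t$ gives a nondecreasing sequence on a grid. It reaches a fixed point $p$ within $kM$ steps. Each step is a convex quadratic program with rational data, which can be solved in polynomial time [10].

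Put $\tilde p=P(p-b(p)/\Gamma)$, so that $\|\tilde p-p\|_\infty\le1/M$. For every $y\in K_t$, the optimality condition for the projection gives
$$\langle b(p),\tilde p-y\rangle\le\Gamma\langle\tilde p-p,\,y-\tilde p\rangle\le\Gamma k/M.$$
Therefore
$$\langle b(p),p-y\rangle\le2\Gamma k/M\le \frac{c(r)}{2j^2}.$$

Use this $p$ as the forecast in place of the one from Lemma 5. Over all rounds, the value exceeds the payoff by at most $\sum_jc(r)/(2j^2)\le c(r)\le\mathrm{OPT}$. So (4) gives
$$\mathrm{ALG}\le(11000L^2+1)\,\mathrm{OPT}.$$
All other steps take polynomial time. This completes the proof of Theorem 1. ∎
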